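\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title[Density of periodic mean actions]
{Density of periodic mean actions for area-preserving diffeomorphisms of the disk}
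\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth area-preserving diffeomorphism of the closed disk, we show that the mean actions of periodic orbits are dense in the interval of mean actions of all invariant probability measures. The same holds for the asymptotic linking number with any fixed invariant measure. No genericity or boundary condition is assumed. The proof uses the mechanism behind the $C^\infty$ closing lemma of Asaoka and Irie, namely spectral invariants and their Weyl law, but it deforms the area form instead of the map. The main new point is a Weyl law which is uniform over all invariant area forms, however concentrated they are.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the closure of the mean action spectrum of an arbitrary area-preserving diffeomorphism of the disk. We begin with the notation. Let $D\subset\R^2$ be the closed unit disk, let $\omega:=\pi^{-1}dx\wedge dy$, and let $\Diff(D,\omega)$ be the group of $C^\infty$ diffeomorphisms of $D$ preserving $\omega$. For $f\in\Diff(D,\omega)$, we write $\cM(f)$ for the set of $f$-invariant Borel probability measures. A periodic orbit is identified with the invariant probability measure it carries, and $\cP(f)\subset\cM(f)$ is the set of periodic orbits in $\interior D$.

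Choose a primitive $\beta$ of $\omega$ and a function $A$ with $dA=f^*\beta-\beta$. The \emph{mean action} of $\nu\in\cM(f)$ is
\[
\cA(\nu):=\int_D A\,d\nu .
\]
Other choices of $\beta$ and $A$ change $\cA$ by a constant. The set $\cA(\cM(f))$ is a compact interval, and our main result says that periodic orbits detect all of it.

\begin{thm}\label{thm:action}
For every $f\in\Diff(D,\omega)$, the set $\cA(\cP(f))$ is dense in $\cA(\cM(f))$.
\end{thm}

The number $\cA(\omega)$ is the Calabi invariant of $f$. All invariant probability measures on $\partial D$ have the same mean action $\theta$, which in the usual normalization is the boundary rotation number.

\begin{cor}\label{cor:calabi}
Every number between $\theta$ and $\cA(\omega)$, including these two, is a limit of mean actions of periodic orbits in $\interior D$.
\end{cor}
\begin{proof}
Both numbers lie in the interval $\cA(\cM(f))$.
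\end{proof}

A second consequence is a theorem of Liv\v{s}ic type for the action, with no hyperbolicity assumption.

\begin{cor}\label{cor:livsic}
If $\inf\cA(\cP(f))>c$, then there is $u\in C^\infty(D)$ such that $A+u\circ f-u>c$ everywhere. If $\cA$ is constant on $\cP(f)$, then the Birkhoff averages of $A$ converge to this constant uniformly on $D$.
\end{cor}
\begin{proof}
Put $A_n:=\frac1n\sum_{i<n}A\circ f^i$. Limits of measures equidistributed on long orbit segments are invariant, so $\min A_n$ and $\max A_n$ converge to the endpoints of $\cA(\cM(f))$. Each $A_n$ has the form $A+u\circ f-u$. Now apply Theorem \ref{thm:action}.
\end{proof}

Theorem \ref{thm:action} is a special case of a result on linking numbers. Fix a path $(f_t)_{t\in[0,1]}$ in $\Diff(D,\omega)$ from the identity to $f$, and continue it by $f_{t+1}=f_t\circ f$. For $z\ne z'$, let $W_n(z,z')\in\R$ be the number of turns made by $f_t(z)-f_t(z')$ for $0\le t\le n$. For $z=z'$, use the vector $df_t(z)(1,0)$ instead. The \emph{asymptotic linking number} of two invariant finite signed measures is
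\[
\lk(\nu,\tau):=\lim_{n\to\infty}\frac1n\iint W_n\,d\nu\,d\tau .
\]
The existence of the limit is recalled in Section 4. Up to an additive constant, $\lk(\,\cdot\,,\omega)$ is the mean action.

\begin{thm}\label{thm:link}
Let $f\in\Diff(D,\omega)$, and let $\tau$ be an $f$-invariant finite signed measure. Then $\{\lk(\gamma,\tau)\mid\gamma\in\cP(f)\}$ is dense in the interval $\{\lk(\nu,\tau)\mid\nu\in\cM(f)\}$.
\end{thm}

\begin{cor}
For all $\nu,\nu'\in\cM(f)$, the number $\lk(\nu,\nu')$ is a limit of numbers $\lk(\gamma,\gamma')$ with $\gamma,\gamma'\in\cP(f)$.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:link} with $\tau=\nu'$ to find $\gamma$, and then with $\tau=\gamma$ to find $\gamma'$.
\end{proof}

\begin{rem}[Earlier work]
Hutchings \cite{H1} proved that $\inf\cA(\cP(f))\le\cA(\omega)$ if $f$ is a rotation near $\partial D$ and $\cA(\omega)<\theta$. These assumptions were removed by Pirnapasov \cite{Pir} and Bramham--Pirnapasov \cite{BP}. Versions for other surfaces are in \cite{Wei,PP,H2}. All these results concern the area measure. They bound its mean action by those of periodic orbits, and do not assert that it is approximated by them.

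For general invariant measures, Bechara Senior, Le Calvez and Pirnapasov \cite{BLP}, continuing \cite{LC2}, showed that the mean action and the linking number of an irrational pseudo-rotation are constant. The preprint \cite{NoH} studies the asymptotic mean action of maps without horseshoes. When $\tau$ is the Dirac mass at an interior fixed point, Theorem \ref{thm:link} is a statement on rotation numbers in an annulus, and follows from Franks' form of the Poincar\'e--Birkhoff theorem \cite{Fr}.

To our knowledge, two questions remained open for general $f$: whether an invariant measure can have mean action outside the closed convex hull of $\cA(\cP(f))$, and whether the closure of $\cA(\cP(f))$ can have gaps. Theorem \ref{thm:action} answers both in the negative. We do not approximate the measures themselves by periodic orbits; an irrational rotation shows that this is impossible in general. Surfaces of positive genus are not treated here.
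\end{rem}

The closing lemmas of Irie \cite{Irie} and Asaoka--Irie \cite{AI} rest on the following idea. Spectral invariants take values in a null set of actions, so they can move only when the actions of periodic orbits move. A Weyl law forces them to move when the volume does. Section 2 turns this idea into an inequality.

We would like to apply that inequality with the map fixed, replacing the area by an invariant measure concentrated mostly on $\nu$ and varying it in the direction $\tau$. A related deformation, along a surface bounded by periodic orbits, is used in \cite{H2}. Our measures are singular and have to be smoothed, so we need a Weyl law whose error is independent of the smoothing. This is proved in Section 3.

Section 4 carries out the deformation and shows that periodic orbits reach the endpoints of the interval in Theorem \ref{thm:link}. In Section 5 we exclude gaps, by combining that result with Nielsen--Thurston theory and the Poincar\'e--Birkhoff theorem.

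\section{Spectral invariants of area-preserving maps}

This section recalls the invariants we use and derives Lemma \ref{lem:path} from their properties.

Fix $a\in(0,1)$. Give $R_a:=[0,a]\times[0,1]$ the form $dx\wedge dy$, and identify its interior with an open disk in a two-sphere of area $1$. Let $\cG_a$ be the group of diffeomorphisms of $R_a$ which preserve $dx\wedge dy$ and are the identity near $\partial R_a$. Hamiltonians are assumed to vanish near $\partial R_a$, and $i_{X_H}(dx\wedge dy)=dH$. Every $\psi\in\cG_a$ is the time-one map of the flow $\psi^t$ of some $H$. With $\beta_0:=x\,dy$, put
\[
\Cal(\psi):=\int_0^1\!\!\int_{R_a}H_t\,dx\,dy\,dt,\qquad
A_\psi:=\int_0^1\bigl(H_t+\beta_0(X_{H_t})\bigr)\circ\psi^t\,dt .
\]
Then $\Cal$ is a homomorphism, and $A_\psi$ is the primitive of $\psi^*\beta_0-\beta_0$ which vanishes near $\partial R_a$. For $k\ge1$, let $\Spec_k(\psi)$ be the set of numbers
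\[
n+\sum_j\sum_{i=0}^{k_j-1}A_\psi(\psi^i(z_j)),\qquad
n\in\Z,\quad \psi^{k_j}(z_j)=z_j,\quad \sum_jk_j=k .
\]

Periodic Floer homology provides functions $c_k:\cG_a\to\R$ with these properties.
\begin{enumerate}
\item[(a)] $k\,c_k(\psi)\in\Spec_k(\psi)$, and $\Spec_k(\psi)$ has measure zero.
\item[(b)] If $\xi\in\cG_a$ is the time-one map of $G$, then
\[
\int_0^1\min G_t\,dt\le c_k(\xi\circ\psi)-c_k(\psi)\le\int_0^1\max G_t\,dt .
\]
\item[(c)] $c_k$ is invariant under conjugation by diffeomorphisms of $R_a$ preserving $dx\wedge dy$.
\item[(d)] $e_k(\psi):=c_k(\psi)-\Cal(\psi)$ tends to $0$ as $k\to\infty$, for each $\psi$.
\end{enumerate}
Here $k\,c_k$ is the degree $k$ spectral invariant of Cristofaro-Gardiner, Humili\`ere and Seyfaddini; for (a) and (b) see \cite{CHS1,CHS2}. Property (c) follows from these two, since on $\supp\psi$ the conjugating map agrees with an element of the connected group $\cG_a$, and the spectrum is constant along a path of conjugates. Property (d) is the Weyl law of Cristofaro-Gardiner--Prasad--Zhang \cite{CPZ} and Edtmair--Hutchings \cite{EH}.

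\begin{lem}\label{lem:path}
Let $(\psi_s)_{s\in[0,1]}$ be a smooth path in $\cG_a$, with $\partial_s\psi_s=X_{G_s}\circ\psi_s$. Suppose that for every $s$, the average of $G_s$ over each periodic orbit of $\psi_s$ of period at most $k$ is at most $b$. Then
\[
e_k(\psi_1)-e_k(\psi_0)\le b-\int_0^1\!\!\int_{R_a}G_s\,dx\,dy\,ds .
\]
\end{lem}
\begin{proof}
The integral equals $\Cal(\psi_1)-\Cal(\psi_0)$, and $s\mapsto c_k(\psi_s)$ is Lipschitz by (b). It suffices to show that its upper right derivative at each $s_0<1$ is at most $b$. Note that $b\ge0$, because points near $\partial R_a$ are fixed.

Put $\psi:=\psi_{s_0}$, and let $P$ be the compact set of its periodic points of period at most $k$. Conjugating $\psi_s$ by the time $s-s_0$ flow of a function $u$ does not affect $c_k$, and it replaces $G_{s_0}$ by $G_{s_0}+u-u\circ\psi^{-1}$. For a suitable $u$, this is the average of the functions $G_{s_0}\circ\psi^{-i}$ over $0\le i<k!$. We may therefore assume that $G_{s_0}\le b$ on $P$.

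Given $\eta>0$, choose a smooth $\chi:R_a\to[0,1]$ which equals $1$ near $P$ and is supported in $\{G_{s_0}<b+\eta\}$. For $r\in[0,1]$, let $\xi_r$ be the flow of $(\chi+r(1-\chi))G_s$ from time $s_0$ to time $s_1>s_0$. Thus $\xi_1\circ\psi=\psi_{s_1}$. If $s_1$ is close to $s_0$, all periodic orbits of period at most $k$ of all the maps $\xi_r\circ\psi$ are close to $P$, and the trajectories of these flows through them stay where $\chi\equiv1$. These orbits and their actions are then independent of $r$, and so is $\Spec_k(\xi_r\circ\psi)$. By (a) and (b), $c_k(\xi_r\circ\psi)$ is a continuous function of $r$ with values in a null set, hence constant. Since $\chi G_s\le b+\eta$ for $s$ near $s_0$, we get
\[
c_k(\psi_{s_1})=c_k(\xi_0\circ\psi)\le c_k(\psi)+(b+\eta)(s_1-s_0).\qedhere
\]
\end{proof}

\section{A Weyl law uniform in the area form}

Let $Q:=[0,1]^2$. A diffeomorphism of $Q$ which is the identity near $\partial Q$ is called \emph{vertical} if it preserves the coordinate $x$, and \emph{horizontal} if it preserves $y$. We show in Lemma \ref{lem:uniform} that, for a product of a given number of such maps, the error in the Weyl law is controlled independently of the maps and of the invariant area form. The construction combines the triangular rearrangements of Knothe \cite{Kn} and Rosenblatt \cite{Ro} with generating functions for products of twist maps, as used in \cite{LC1}.

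\begin{defn}
Let $N$ be a positive even integer. A \emph{chain} of length $N$ and mass $a$ is a sequence $\m=(m_0,\dots,m_N)$ of positive smooth densities on $Q$, each of integral $a$, such that:
\begin{itemize}
\item $m_N=m_0$, and all the $m_i$ coincide near $\partial Q$;
\item $m_{i-1}$ and $m_i$ have the same $x$-marginal if $i$ is odd, and the same $y$-marginal if $i$ is even.
\end{itemize}
\end{defn}

Chains of given length and mass form a convex set. We write
\[
h_i(x,y):=\int_{[0,x]\times[0,y]}m_i
\]
for the distribution function of $m_i$. For odd $i$ there is a unique vertical diffeomorphism $\ph_i$ pushing $m_{i-1}$ to $m_i$, and for even $i$ a unique horizontal one. They are determined by
\begin{equation}\label{eq:rearr}
(\partial_xh_i)\circ\ph_i=\partial_xh_{i-1}\quad(i\text{ odd}),\qquad
(\partial_yh_i)\circ\ph_i=\partial_yh_{i-1}\quad(i\text{ even}).
\end{equation}
The \emph{return map} $\Phi:=\ph_N\circ\dots\circ\ph_1$ preserves $m_0$. For $z\in Q$ we put $z_0:=z$ and $z_i:=\ph_i(z_{i-1})$. The diffeomorphism
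\[
\iota:Q\to R_a,\qquad
\iota(x,y):=\Bigl(h_0(x,1),\ \frac{\partial_xh_0(x,y)}{\partial_xh_0(x,1)}\Bigr)
\]
has Jacobian $m_0$. Hence for $a<1$ we can define $e_k(\m):=e_k(\iota\circ\Phi\circ\iota^{-1})$.

\begin{lem}\label{lem:uniform}
Fix $N$ and $a\in(0,1)$. Then $e_k(\m)\to0$ as $k\to\infty$, uniformly over all chains $\m$ of length $N$ and mass $a$.
\end{lem}

The proof needs an estimate along segments of chains. Given two chains $\m^0,\m^1$ of the same length and mass, let $\m^s:=(1-s)\m^0+s\m^1$. Let $\Phi_s$ be its return map, put $\dot h_i:=h_i^1-h_i^0$, and define
\begin{equation}\label{eq:K}
K_s(z):=\sum_{i\text{ odd}}\bigl(\dot h_i(z_i)-\dot h_{i-1}(z_{i-1})\bigr),
\end{equation}
where the points $z_i$ are those of the chain $\m^s$.

\begin{lem}\label{lem:segment}
Suppose that for every $s$, the average of $K_s$ over each periodic orbit of $\Phi_s$ of period at most $k$ is at most $b$. Then
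\[
e_k(\m^1)-e_k(\m^0)\le b-\int_0^1\!\!\int_QK_s\,m_0^s\,dx\,dy\,ds .
\]
\end{lem}
\begin{proof}
We compute on $[0,1]\times Q$, viewing $\ph_i$, $\Phi$ and $\iota$ as maps which preserve the coordinate $s$. Put $\lambda_i:=\partial_yh_i\,dy$, so that $dh_i=\partial_xh_i\,dx+\lambda_i+\dot h_i\,ds$. By \eqref{eq:rearr}, we have $\ph_i^*\lambda_i=\lambda_{i-1}$ for even $i$, while for odd $i$
\[
d(h_i\circ\ph_i-h_{i-1})=\ph_i^*\lambda_i-\lambda_{i-1}+(\dot h_i\circ\ph_i-\dot h_{i-1})\,ds .
\]
Pulling back and summing gives
\begin{equation}\label{eq:S}
dS=\Phi^*\lambda_0-\lambda_0+K\,ds,\qquad
S(z):=\sum_{i\text{ odd}}\bigl(h_i(z_i)-h_{i-1}(z_{i-1})\bigr).
\end{equation}
The function $S$ vanishes near the bottom edge of $Q$, where the $h_i$ coincide. By \eqref{eq:S} it vanishes near all of $\partial Q$.

Let $\psi_s:=\iota_s\circ\Phi_s\circ\iota_s^{-1}$, and let $G_s$ generate this path. On $[0,1]\times R_a$ we have
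\[
dA_\psi=\psi^*\beta_0-\beta_0+(G\circ\psi)\,ds .
\]
The form $\iota^*\beta_0-\lambda_0$ is closed on each slice $\{s\}\times Q$, so it equals $du+v\,ds$ for some functions $u,v$. Pull the last identity back by $\iota$ and subtract \eqref{eq:S}:
\[
d\bigl(A_\psi\circ\iota-S-u\circ\Phi+u\bigr)=\bigl(G\circ\iota\circ\Phi-K+v\circ\Phi-v\bigr)\,ds .
\]
The function differentiated on the left is constant on each slice and vanishes near $\partial Q$, so it is zero. Therefore $K_s$ and $G_s\circ\iota_s$ have the same integral against every $\Phi_s$-invariant measure, and Lemma \ref{lem:path} applies.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:uniform}}]
Apply Lemma \ref{lem:segment} with $b=\sup_s\|K_s\|_{C^0}$, and then exchange the two chains. This gives, for every $k$,
\begin{equation}\label{eq:lip}
|e_k(\m^1)-e_k(\m^0)|\le2N\max_i\|h_i^1-h_i^0\|_{C^0}.
\end{equation}

Given a chain, consider the diffeomorphisms of $[0,1]$
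\[
p(x):=\frac1{Na}\sum_{i=1}^Nh_i(x,1),\qquad q(y):=\frac1{Na}\sum_{i=1}^Nh_i(1,y).
\]
Pushing every $m_i$ forward by $p\times q$ produces a chain whose return map is conjugate to $\Phi$ by $p\times q$. By (c), it has the same $e_k$. Its marginals have density at most $Na$, so its distribution functions are $N$-Lipschitz in each variable.

It is thus enough to treat chains with this Lipschitz property. By the Arzel\`a--Ascoli theorem, they form a totally bounded set for the distance on the right of \eqref{eq:lip}. On this set the functions $e_k$ are equicontinuous by \eqref{eq:lip}, and they tend to $0$ pointwise by (d). Hence they tend to $0$ uniformly.
\end{proof}

\section{Extreme values of linking numbers}

We now work on the plane. All measures are finite and compactly supported, and $\|\tau\|$ denotes total variation.

Let $g$ be a compactly supported diffeomorphism of $\R^2$. For $z\ne z'$, let $W_g(z,z')$ be the number of turns of $g_t(z)-g_t(z')$ along a compactly supported isotopy from the identity to $g$. This does not depend on the isotopy, and
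\[
W_{g'\circ g}=W_g+W_{g'}\circ(g\times g).
\]
As $(z,z')$ approaches a point of the diagonal, the limit values of $W_g$ are the numbers of turns of tangent vectors at that point. They differ from each other by less than $1/2$. Using a partition of unity, we can therefore choose a continuous function $w_g$ on $\R^2\times\R^2$ with $|w_g-W_g|\le1$ off the diagonal. By continuity, $w$ satisfies the identity above everywhere, with an error at most $3$. It follows that for $g$-invariant signed measures the limit
\[
\lk_g(\sigma,\tau):=\lim_{n\to\infty}\frac1n\iint w_{g^n}\,d\sigma\,d\tau
\]
exists, and that
\begin{equation}\label{eq:w}
\Bigl|\iint w_{g^n}\,d\sigma\,d\tau-n\lk_g(\sigma,\tau)\Bigr|\le3\|\sigma\|\,\|\tau\| .
\end{equation}
So $\lk_g$ is symmetric and bilinear, and it is weakly continuous on invariant probability measures supported in a fixed compact set. The functions $w_{g^n}\circ(g\times g)-w_{g^n}$ are bounded uniformly in $n$. Hence, if $\tau$ is $g$-invariant, $\sigma$ is $g^n$-invariant and $\bar\sigma:=\frac1n\sum_{i<n}g^i_*\sigma$, then
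\begin{equation}\label{eq:iterate}
\lk_{g^n}(\sigma,\tau)=n\lk_g(\bar\sigma,\tau).
\end{equation}

In the rest of this section $F$ is a compactly supported area-preserving diffeomorphism of $\R^2$, and $\lk:=\lk_F$. Our goal is the following.

\begin{lem}\label{lem:sup}
For every $F$-invariant probability measure $\nu$ and every $F$-invariant signed measure $\tau$,
\[
\lk(\nu,\tau)\le\sup\{\lk(\gamma,\tau)\mid\gamma\text{ is a periodic orbit of }F\}.
\]
\end{lem}

We first relate linking to the sums which appeared in Section 3.

\begin{lem}\label{lem:cross}
Any diffeomorphism $g$ supported in $\interior Q$ can be written as $g_l\circ\dots\circ g_1$ with $l$ even, where $g_i$ is vertical for odd $i$ and horizontal for even $i$. Let $\rho$ be a smooth signed density on $Q$, let $h_i$ be the distribution function of its image under $g_i\circ\dots\circ g_1$, and put $z_i:=g_i\circ\dots\circ g_1(z)$. Then
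\[
\Bigl|\sum_{i\text{ odd}}\bigl(h_i(z_i)-h_{i-1}(z_{i-1})\bigr)-\int_Qw_g(z,z')\rho(z')\,dz'\Bigr|\le2\|\rho\| .
\]
\end{lem}
\begin{proof}
The map $g$ is isotopic to the identity with support in $\interior Q$, so it is a product of such maps which are $C^1$ close to the identity. If $(u,v)$ is one of them, then $(x,y)\mapsto(x,v(x,y))$ is vertical, and $(u,v)$ is this map followed by a horizontal one. This gives the factorization.

Let $\chi$ be the indicator function of the open first quadrant. Since $h_i(z_i)=\int\chi(z_i-z'_i)\rho(z')\,dz'$, the sum in the statement is the integral against $\rho$ of
\[
\kappa(z,z'):=\sum_{i\text{ odd}}\bigl(\chi(z_i-z_i')-\chi(z_{i-1}-z'_{i-1})\bigr).
\]
For almost every $z'$, none of the vectors $z_i-z_i'$ lies on a coordinate axis. Join the identity to each $g_i$ by linear interpolation, which is an isotopy. The difference vector then moves along vertical segments for odd $i$ and along horizontal segments for even $i$. Thus $\kappa(z,z')$ is the algebraic number of times it crosses the positive $x$-axis. Hence $|\kappa-W_g|\le1$ and $|\kappa-w_g|\le2$.
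\end{proof}

The next formula is known (see \cite{GG,Be}). We include the short proof which our setting provides.

\begin{lem}\label{lem:actionlink}
Suppose that $F$ is supported in $\interior Q$. Let $\mu$ be Lebesgue measure on $Q$, and let $A_F$ be the compactly supported primitive of $F^*\beta_0-\beta_0$. Then $\int A_F\,d\nu=\lk(\nu,\mu)$ for every invariant probability measure $\nu$ on $Q$.
\end{lem}
\begin{proof}
Factor $F^n$ as in Lemma \ref{lem:cross} and take $\rho=1$. The images of $\rho$ form a chain with $\lambda_0=\beta_0$. The identity \eqref{eq:S}, which holds for any mass, shows that $S=\sum_{i<n}A_F\circ F^i$. By Lemma \ref{lem:cross}, $S$ differs from $\int w_{F^n}(\,\cdot\,,z')\,d\mu(z')$ by at most $2$. Integrate against $\nu$, divide by $n$, and let $n\to\infty$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:sup}}]
Call the supremum $b$. A Dirac mass outside a round disk containing $\supp F$ has zero linking number with every invariant measure. After subtracting a multiple of it from $\tau$ and rescaling, we may assume that $\tau=\tau_1-\tau_0$, where $\tau_0,\tau_1$ are invariant probability measures. After a similarity of the plane, $F$, $\nu$, $\tau_0$ and $\tau_1$ are supported in $\interior Q$. Fix $\delta\in(0,1/3)$ and put
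\[
\rho_s:=(1-3\delta)\nu+\delta\bigl((1-s)\tau_0+s\tau_1\bigr),\qquad
\mu_s:=\rho_s+\delta\mu\qquad(0\le s\le1).
\]
These measures are invariant, and $\mu_s$ has mass $a:=1-\delta$.

Fix $n\ge1$, and factor $g:=F^n$ as $g_{N-2}\circ\dots\circ g_1$ by Lemma \ref{lem:cross}. By Lemma \ref{lem:uniform}, there is $k$ such that
\begin{equation}\label{eq:k}
|e_k(\m)|\le\delta\quad\text{for all chains $\m$ of length $N$ and mass $a$}.
\end{equation}
It is essential that $k$ is chosen before the smoothing scale $\ep$ below.

\medskip
\noindent\textbf{A segment of chains.}
Let $\eta_z$ be a standard mollifier of radius $\ep$ centered at $z$. Put $p_z:=g_*\eta_z$ and $q_z:=\eta_{g(z)}$, and let $r_z$ be the product of the $x$-marginal of $p_z$ and the $y$-marginal of $q_z$. These three probability densities are supported in the square of side $C\ep$ centered at $g(z)$, where $C$ depends only on $g$. For small $\ep$, define
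\begin{align*}
m_0^s=m_N^s&:=\delta+\int\eta_z\,d\rho_s(z),\\
m_i^s&:=(g_i)_*m_{i-1}^s\qquad(1\le i\le N-2),\\
m_{N-1}^s&:=\delta+\int r_z\,d\rho_s(z).
\end{align*}
Since $g$ preserves both $\mu$ and $\rho_s$, we have
\[
m^s_{N-2}=\delta+\int p_z\,d\rho_s(z),\qquad m_N^s=\delta+\int q_z\,d\rho_s(z).
\]
So the marginals match as required, and $\m^s$ is a chain depending affinely on $s$. Its first $N-2$ maps are the $g_i$.

The last two maps move points by at most $C\ep$. Indeed, on any vertical line the restrictions of $p_z$ and $r_z$ have equal mass and are supported in a common interval of length $C\ep$. The distribution functions $U,U'$ of $m^s_{N-2},m^s_{N-1}$ along that line therefore satisfy
\[
U'(y-C\ep)\le U(y)\le U'(y+C\ep).
\]
This bounds the displacement of $\ph_{N-1}$, and the same argument on horizontal lines applies to $\ph_N$. Consequently $\Phi_s\to g$ as $\ep\to0$, uniformly on $Q$ and in $s$.

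\medskip
\noindent\textbf{The estimate.}
Let $\Lambda(z):=\int w_g(z,z')\,d\tau(z')$, a continuous function. Each $\dot h_i$ is $\delta$ times a difference of two probability distribution functions, so the term $i=N-1$ in \eqref{eq:K} is at most $2\delta$ in absolute value. To the other terms we apply Lemma \ref{lem:cross} with $\rho=\delta\int\eta_z\,d\tau(z)$, for which $\|\rho\|\le2\delta$. For small $\ep$ we obtain
\[
|K_s-\delta\Lambda|\le7\delta\quad\text{on }Q .
\]

By \eqref{eq:w} and \eqref{eq:iterate}, the average of $\Lambda$ over any periodic orbit of $g$ is at most $nb+6$. As $\ep\to0$, periodic orbits of $\Phi_s$ of period at most $k$ accumulate only on periodic orbits of $g$. So for small $\ep$ and all $s$, the average of $K_s$ over each of them is at most $\delta(nb+14)$.

On the other hand, $\int\Lambda\,d\mu_s\ge n\lk(\mu_s,\tau)-6$ by \eqref{eq:w}, and $m_0^s\to\mu_s$ weakly. So for small $\ep$ and all $s$,
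\[
\int_QK_s\,m_0^s\,dx\,dy\ge\delta\bigl(n\lk(\mu_s,\tau)-14\bigr).
\]
Lemma \ref{lem:segment} and \eqref{eq:k} now give
\[
-2\delta\le\delta(nb+14)-\delta\bigl(n\lk(\mu_{1/2},\tau)-14\bigr),
\]
that is, $\lk(\mu_{1/2},\tau)\le b+30/n$. Let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:action} and \ref{thm:link}}

It remains to exclude gaps. We start with the case of linking with finitely many fixed points.

\begin{lem}\label{lem:conn}
Let $g$ be a compactly supported area-preserving diffeomorphism of $\R^2$, and let $X$ be a finite set of fixed points of $g$. For an invariant probability measure $\sigma$, put
\[
L(\sigma):=\bigl(\lk_g(\sigma,\delta_p)\bigr)_{p\in X}\in\R^X .
\]
Let $\cR$ be the closure of the set of values of $L$ on periodic orbits. Then the points $L(\delta_p)$, $p\in X$, all lie in one connected component of $\cR$.
\end{lem}
\begin{proof}
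We may assume that $X$ has at least two points. By \eqref{eq:iterate}, we may also replace $g$ by an iterate. Take a closed round disk whose interior contains $X$ and $\supp g$, and replace each $p\in X$ by its circle of directions. This gives a compact surface $\Sigma$ of negative Euler characteristic, on which $g$ acts.

The maps $u(z):=(\frac1{2\pi}\arg(z-p))_{p\in X}$ and $\Theta(z):=(W_g(z,p))_{p\in X}$ extend continuously to $\Sigma$, with values in $(\R/\Z)^X$ and $\R^X$. The map $\Theta$ is a lift of $u\circ g-u$. Its integral against an invariant probability measure on $\Sigma$ is the value of $L$ on the image of that measure in the plane.

By Thurston's classification \cite{Th,FLP}, after passing to an iterate, $g$ is isotopic relative to $\partial\Sigma$ to a homeomorphism $\ph$ of the following form. There are finitely many disjoint essential closed annuli, including a collar of each boundary circle. Each annulus, each of its boundary curves and each complementary piece is $\ph$-invariant. Each piece has negative Euler characteristic, and on it $\ph$ is either the identity or pseudo-Anosov.

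Continue $\Theta$ along the isotopy to a lift $\Theta_\ph$ of $u\circ\ph-u$. We call $\int\Theta_\ph\,d\sigma$ the \emph{vector} of a $\ph$-invariant probability measure $\sigma$. Let $\hat u$ be a lift of $u$ to the universal cover $\hat\Sigma$. If $\hat g$ and $\hat\ph$ are lifts which correspond under the isotopy, then there is a single $\kappa\in\Z^X$ such that
\begin{equation}\label{eq:lift}
\Theta=\hat u\circ\hat g-\hat u+\kappa,\qquad
\Theta_\ph=\hat u\circ\hat\ph-\hat u+\kappa .
\end{equation}
The analogous statement holds for iterates and Birkhoff sums.

Let $C$ be a boundary curve of one of the annuli. Choose a component $\hat C$ of its preimage, a generator $T$ of the stabilizer of $\hat C$, and a lift $\hat\ph$ preserving $\hat C$. Let $r$ be the translation number of $\hat\ph|_{\hat C}$ with respect to $T$, and let $e$ be the constant $\hat u\circ T-\hat u$. By \eqref{eq:lift}, every invariant probability measure on $C$ has the vector
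\[
v(C):=\kappa+re .
\]

To each closed piece we associate the set of vectors of the invariant measures on it. To each annulus, with boundary $C_0\cup C_1$, we associate the segment $[v(C_0),v(C_1)]$. These finitely many sets are compact and convex, and adjacent regions give sets which intersect. Their union $V$ is therefore connected, and it contains every $L(\delta_p)$. We claim that each of these sets is a single point or is contained in $\cR$. This proves the lemma: if $V$ is not a point, it has no isolated points, and so $V\subset\cR$.

On an identity piece, $\Theta_\ph$ is continuous with values in $\Z^X$, so the associated set is a point. Two cases remain.

\medskip
\noindent\textbf{Pseudo-Anosov pieces.}
Collapse each boundary curve of the piece to a point. By the computation of $v(C)$, the vector descends to a continuous function on the invariant probability measures of the collapsed map. That map is a finite-to-one factor of a mixing subshift of finite type \cite{FLP}. Hence its nonsingular periodic orbits, away from the collapsed points, are dense among these measures \cite{Si}.

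Let $z$ lie on such an orbit, of period $j$. Its Nielsen class for $\ph^j$ has nonzero index \cite{JG}. So if a lift of $\ph^j$ fixes a point above $z$, the corresponding lift of $g^j$ also has a fixed point. By \eqref{eq:lift} for the $j$-th iterates, this gives a periodic orbit of $g$ on which $L$ equals the vector of the orbit of $z$. Thus the set associated with the piece lies in $\cR$.

\medskip
\noindent\textbf{Annuli.}
Use the same $T$ and $\hat\ph$ for $C_0$ and $C_1$, so that $v(C_i)=\kappa+r_ie$. We may assume that $r_0\ne r_1$. Give $\Sigma$ a hyperbolic metric with geodesic boundary, and compactify $\hat\Sigma$ to a closed disk by adding its ideal points. Removing the two fixed points of $T$ and dividing by $T$ gives a closed annulus $Z$, whose interior covers $\interior\Sigma$.

The maps $\hat g$ and $\hat\ph$ extend to the closed disk and commute with $T$. They agree on its boundary, since the isotopy is stationary on $\partial\Sigma$ and moves points a bounded distance. Their translation numbers over the two components of $\partial Z$ are $r_0$ and $r_1$. This is clear if $C_i\subset\partial\Sigma$. Otherwise, an iterate of the map induced by $\hat\ph$ on $Z$ preserves a ray joining the closed lift of $C_i$ to an ideal point on the same side. One takes a lifted prong if the adjacent piece is pseudo-Anosov, and any such ray in the lifted piece if it is an identity piece.

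The map induced by $\hat g$ on $\interior Z$ changes the pullback of $\beta_0$ by an exact form, and so do its iterates. By Stokes' theorem, every essential simple closed curve in $\interior Z$ meets its image under each iterate. We now use the Poincar\'e--Birkhoff theorem in Ker\'ekj\'art\'o's form \cite{Gu}: if a homeomorphism of a closed annulus is isotopic to the identity and has this intersection property, then any lift which moves the two boundary lines in opposite directions has a fixed point.

It follows that for every rational $i/j$ strictly between $r_0$ and $r_1$, the map $T^{-i}\hat g^j$ has a fixed point, necessarily in $\interior\hat\Sigma$. By \eqref{eq:lift}, it projects to a periodic orbit of $g$ on which $L$ equals $\kappa+(i/j)e$. So the segment lies in $\cR$.
\end{proof}

\begin{lem}\label{lem:plane}
Let $F$ be a compactly supported area-preserving diffeomorphism of $\R^2$, and let $\tau$ be an invariant signed measure. The values of $\lk_F(\,\cdot\,,\tau)$ on periodic orbits are dense in the interval of its values on invariant probability measures.
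\end{lem}
\begin{proof}
It is enough to consider measures on a closed round disk whose interior contains $\supp F$ and $\supp\tau$. By Lemma \ref{lem:sup} for $\pm\tau$, both endpoints of the interval are limits of periodic values. Suppose that some interior point $c$ is not. Let $P_-$ and $P_+$ be the weak closures of the sets of periodic orbits with value less than $c$ and greater than $c$. These are nonempty compact sets.

For $(\nu_-,\nu_+)\in P_-\times P_+$ we have $\lk_F(\tau,\nu_+-\nu_-)\ne0$. Since $\tau$ is a linear combination of invariant probability measures, one of those has nonzero linking number with $\nu_+-\nu_-$. Lemma \ref{lem:sup}, now applied to the signed measures $\pm(\nu_+-\nu_-)$, gives a periodic orbit $\gamma$ with $\lk_F(\nu_+,\gamma)\ne\lk_F(\nu_-,\gamma)$. By continuity and compactness, there are periodic orbits $\gamma_1,\dots,\gamma_l$ such that the map
\[
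\ell:=\bigl(\lk_F(\,\cdot\,,\gamma_j)\bigr)_{1\le j\le l}
\]
sends $P_-$ and $P_+$ to disjoint compact sets.

Choose periodic orbits $\gamma_\pm\in P_\pm$. Let $X$ be the union of $\gamma_\pm$ and the $\gamma_j$, let $n$ be a common period, and apply Lemma \ref{lem:conn} to $g:=F^n$. By \eqref{eq:iterate}, there is a linear map $\Pi:\R^X\to\R^l$ with $\Pi(L(\sigma))=\ell(\bar\sigma)$ for every periodic orbit $\sigma$ of $g$. Thus $\Pi(\cR)\subset\ell(P_-)\sqcup\ell(P_+)$. But by Lemma \ref{lem:conn}, a connected subset of $\Pi(\cR)$ contains both $\ell(\gamma_-)$ and $\ell(\gamma_+)$. This is a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:link}}]
The path $(f_t)$ is generated by a Hamiltonian on $D$. Extend it to $\R^2$ with compact support, and let $F$ be the time-one map. Then $\lk_F$ agrees with $\lk$ on measures supported in $D$.

If $|z|\ge1$ and $z',z''\in\interior D$, then the vectors $z-z'$ and $z-z''$ lie in a common open half-plane, and this remains true along the isotopy. Hence $|W_{F^n}(z,z')-W_{F^n}(z,z'')|\le1$. By continuity, $|w_{F^n}(z,z')-w_{F^n}(z,z'')|\le3$ for all $z',z''\in D$. For invariant measures $\sigma$ and $\tau'$, it follows that
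\begin{equation}\label{eq:outside}
\lk_F(\sigma,\tau')=0\quad\text{if }\ \supp\sigma\cap\interior D=\emptyset,\ \ \supp\tau'\subset D,\ \ \tau'(D)=0 .
\end{equation}

Choose $\nu_\partial\in\cM(f)$ supported on $\partial D$. By \eqref{eq:outside}, $\lk(\,\cdot\,,\nu_\partial)$ is constant on $\cM(f)$. We may thus replace $\tau$ by $\tau-\tau(D)\nu_\partial$, and assume that $\tau(D)=0$. Then $\lk_F(\gamma,\tau)=0$ for every periodic orbit $\gamma$ of $F$ outside $\interior D$.

By Lemma \ref{lem:plane}, every nonzero point of the interval $I:=\{\lk(\nu,\tau)\mid\nu\in\cM(f)\}$ is a limit of values on $\cP(f)$. This proves the theorem unless $I=\{0\}$. In that case we need only know that $\cP(f)\ne\emptyset$. This holds because $f$ has recurrent points in $\interior D$, and hence a fixed point there by Brouwer's plane translation theorem.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:action}}]
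Keep the extension $F$, and let $B$ be a square whose interior contains $D$ and $\supp F$. By Lemma \ref{lem:actionlink} and rescaling, $\cA$ differs from $\lk_F(\,\cdot\,,\omega|_B)$ by a constant on $\cM(f)$. By \eqref{eq:outside}, the function $\lk_F(\,\cdot\,,\omega|_{B\setminus D})$ is constant on $\cM(f)$. So $\cA$ differs from $\lk(\,\cdot\,,\omega|_D)$ by a constant, and Theorem \ref{thm:link} with $\tau=\omega|_D$ completes the proof.
\end{proof}

\end{document}
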